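\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\epsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\diag}{diag}

\title{Submodular Minimization in $\tilde O(\sqrt n)$ Rounds,\\
and Nearly Tight Bounds for Approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
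We give a randomized algorithm that minimizes a submodular function on $n$
elements, with integer values bounded by $M$, using $\mathrm{poly}(n,\log M)$
value queries in $O(\sqrt n\,\log n\,\log(nM))$ adaptive rounds. To our
knowledge, no bound of $o(n)$ rounds was known once $M\ge n$. For functions
with values in $[-1,1]$ and additive error $\eps$, a second algorithm needs only
$O(\log n/\eps)$ rounds. We show that this is optimal up to the logarithm
whenever $\eps\ge\tilde\Omega(n^{-1/3})$.

Both algorithms minimize a norm over the base polytope by working on the dual
function, as in the Mirror Descent proof of the Approximate Carath\'eodory
Theorem. The new ingredient is to query the dual function at randomly perturbed
points, and to optimize the shape of the perturbation together with the point.

As an application, we solve matroid intersection in $O(\sqrt n\log^2 n)$ rounds
of rank queries, improving on $\tilde O(n^{2/3})$.
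\end{abstract}

\section{Introduction}

A function $f$ on the subsets of an $n$-element set $V$ is submodular if
$f(S)+f(T)\ge f(S\cup T)+f(S\cap T)$ for all $S,T$. A classical theorem of
Gr\"otschel, Lov\'asz and Schrijver~\cite{GLS} says that polynomially many
evaluations suffice to minimize such a function. The standard algorithms,
however, choose their evaluations in long chains, each waiting for the answer
to the last. We study how short these chains can be.

\begin{center}
\fbox{\begin{minipage}{0.95\textwidth}
\underline{The Parallel Submodular Minimization Problem}

Given a value oracle for a submodular $f:2^V\to[-1,1]$ with $f(\emptyset)=0$,
and $\eps\in(0,1)$, find with probability at least $2/3$ a set $S$ with
$f(S)\le\min f+\eps$. Queries are asked in rounds, and may depend only on the
answers from earlier rounds. How many rounds are needed if the total number of
queries is polynomial?
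\end{minipage}}
\end{center}

We call such a set an \emph{$\eps$-minimizer}. Exact minimization of a function
with integer values in $[-M,M]$ is the case $\eps=1/(2M)$.

Cutting plane methods need $O(n\log n)$ rounds~\cite{Jiang}. Chakrabarty,
Graur, Jiang and Sidford proved that $\Omega(n/\log n)$ rounds are necessary
when $\eps$ is exponentially small~\cite{CGJS22}, and gave an algorithm with
$\tilde O(n^{1/3}\eps^{-2/3})$ rounds~\cite{CGJS23}. For polynomially bounded
functions the best lower bound is $\tilde\Omega(n^{1/3})$, due to Chakrabarty,
Chen and Khanna~\cite{CCK}. Two problems remain. The first is whether a
sublinear number of rounds suffices for every $\eps\ge1/\mathrm{poly}(n)$; the
bound of~\cite{CGJS23} is already linear at $\eps=1/n$. The second is whether a
power of $n$ is needed at all when $\eps$ is a constant.

We settle both. Our main result (Theorem~\ref{thm:weak}) is an algorithm with
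\[
O\big(\sqrt n\,\log n\,\log(n/\eps)\big)\ \text{rounds and}\quad
\mathrm{poly}(n,\log(1/\eps))\ \text{queries}.
\]
Our second result (Theorem~\ref{thm:md}) is an algorithm with $O(\log n/\eps)$
rounds and $O(n^2\log n/\eps^2)$ queries.

Our third result (Corollary~\ref{cor:lower}) is a lower bound of
$\Omega(\min\{1/\eps,(n/\log n)^{1/3}\})$ rounds. The instances of~\cite{CCK}
give a dependence of order $\eps^{-1/2}$. Thus the round complexity is
$\tilde\Theta(1/\eps)$ for $\eps\ge\tilde\Omega(n^{-1/3})$. For smaller
inverse-polynomial $\eps$ it lies between $\tilde\Omega(n^{1/3})$ and
$\tilde O(\sqrt n)$, and we do not determine the exponent.

\subsection{Our techniques: mirror descent with a perturbed oracle}

Mirrokni, Paes Leme, Vladu and Wong~\cite{MPVW} minimize an $\ell_p$ norm over a
polytope, for $p\ge2$, by running Mirror Descent on its support function over
the dual ball. Every subgradient is a vertex, the average of these vertices is
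the answer, and the number of steps does not depend on the dimension.

Submodular minimization amounts to minimizing the $\ell_1$ norm over the base
polytope, and for $p=1$ there is no such theorem: the center of a simplex is far
in $\ell_1$ from every average of $o(n)$ vertices. But a single round can return
the average of many vertices. We therefore call the linear optimization oracle
at many random perturbations of the current point, which gives the gradient of a
smoothed dual function. Submodularity makes its Hessian a graph Laplacian, and we
use this in two ways.

A Laplacian is dominated by twice its diagonal, so the diagonal is a natural
mirror map on the cube. The difficulty is that it changes from step to step.
However, the diagonal is comparable to the derivative of the smoothed function
with respect to the \emph{size of the noise} in each coordinate. If we adjust the
noise as the iterate moves, the cost of changing the mirror map telescopes. This
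gives $O(\log n/\eps)$ rounds.

A Laplacian is also a nonnegative combination of fewer than $n^2$ fixed rank-one
matrices. For the second algorithm we take Gaussian noise and optimize its entire
covariance, with a log-determinant barrier. A union bound over the $n^2$
directions shows that this problem is well conditioned near its central path.
The path can then be followed in $\tilde O(\sqrt n)$ steps, each costing one
round.

For the lower bound we hide a random bisection in each of a sequence of layers,
so that a round of queries exposes at most one more layer.

\subsection{Applications}

\paragraph{Weakly polynomial minimization.}
The path-following algorithm asks $\mathrm{poly}(n/\eps)$ queries. We remove the
polynomial dependence on $1/\eps$ by solving to inverse-polynomial accuracy,
restricting $f$ to a lattice generated by near-minimizers, and rescaling.

\paragraph{Matroid intersection.}
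With rank oracles, Blikstad~\cite{Blikstad} gave the first algorithm with a
sublinear number of rounds, and Blikstad and Tu~\cite{BT} reached
$\tilde O(n^{2/3})$. We find a largest common independent set in
$O(\sqrt n\log^2 n)$ rounds.

\subsection{Related work}

The first lower bound for our problem, $\Omega(\log n/\log\log n)$, is due to
Balkanski and Singer~\cite{BS}. Our lower bound follows the hidden-partition
method of~\cite{BS,CCK}, whose analogue for convex functions goes back to
Nemirovski~\cite{Nem}. Graur, Jiang and Sidford~\cite{GJS} obtain few rounds
under the promise that there is a small minimizer.

Randomized smoothing was used for parallel convex optimization by Duchi, Bartlett
and Wainwright~\cite{DBW}. Reusing Gaussian samples at nearby points by
reweighting comes from Bubeck et al.~\cite{BJLLS} and Carmon et
al.~\cite{ReSQue}, and underlies the algorithm of~\cite{CGJS23}. Those methods
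use isotropic noise of a prescribed size.

A quadratic mirror map on the cube with weights supplied by the opponent is
Sherman's idea of area convexity~\cite{Sherman}; see also~\cite{JT}. Its
guarantee involves the logarithm of the number of vertices, which can be of order
$n\log n$ for a base polytope. Our extrapolation step is the optimistic step of
Rakhlin and Sridharan~\cite{RS}. The objective of Section~\ref{sec:path} is the
Gaussian variational approximation, whose convexity in a factor of the covariance
is known~\cite{CB}. Its $\sqrt n$ schedule is that of interior point
methods~\cite{NN}, and the adaptive covariance plays a role similar to that of
the weights of Lee and Sidford~\cite{LS}.

\section{Preliminaries}

\subsection{Notation}

We assume $n\ge2$, use natural logarithms, and put $\ell=\log(2n)+1$. We write
$|x|$ for the Euclidean norm, and $\norm X$, $\norm X_F$ for the operator and
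Frobenius norms. Also $\sym X=(X+X^\top)/2$. For vectors, $x\circ y$, $x^2$ and
inequalities are coordinatewise, and $y(S)=\sum_{i\in S}y_i$. Algorithms may use
real arithmetic and sample from the Gaussian and logistic distributions.

\subsection{The base polytope and its dual function}

We recall some standard facts; see~\cite{Edmonds,Bach}. The base polytope of $f$
is
\[
\B=\{y\in\R^V:\ y(S)\le f(S)\text{ for all }S,\ \ y(V)=f(V)\}.
\]
The positive coordinates of $y\in\B$ sum to at most $1$, so $\norm y_1\le3$.
Our dual function is the Lov\'asz extension $\phi(z)=\max_{y\in\B}\ip yz$. If $z$
has distinct coordinates, the maximum is attained at the greedy vertex
$g(z)=\nabla\phi(z)$, where
\begin{equation}\label{eq:greedy}
g_i(z)=f\big(i\mid\{j:z_j>z_i\}\big),\qquad f(i\mid S):=f(S\cup\{i\})-f(S).
\end{equation}
Computing $g(z)$ or $\phi(z)$ takes $n$ queries and one round. With
$S_\theta=\{i:z_i>\theta\}$, every $y\in\B$ satisfies
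\begin{equation}\label{eq:level}
\phi(z)-\ip yz=\int_{\R}\big(f(S_\theta)-y(S_\theta)\big)\,d\theta,
\end{equation}
and the integrand is nonnegative. One round also finds the best level set
$S_\theta$.

\begin{lemma}[Rounding]\label{lem:round}
Let $y\in\B$, and let $S$ be the level set of $x$ with the smallest value.
\begin{enumerate}
\item[(a)] If $x\in[-1,1]^n$, then $f(S)-\min f\le\frac12(\phi(x)+\norm y_1)$.
\item[(b)] For any $x$ and any $\theta_0>0$,
$f(S)-\min f\le(\phi(x)-\ip yx)/\theta_0+n\theta_0+\norm{x+y}_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\min f\ge\sum_i\min(y_i,0)=\frac12(f(V)-\norm y_1)$. For (a),
\eqref{eq:level} gives $\int_{-1}^1f(S_\theta)\,d\theta=\phi(x)+f(V)$. For (b),
it gives a $\theta\in[0,\theta_0]$ with
$f(S_\theta)\le y(S_\theta)+(\phi(x)-\ip yx)/\theta_0$. Now $y_i\le|x_i+y_i|$ for
$i\in S_\theta$, and $-y_i\le\theta_0+|x_i+y_i|$ for $i\notin S_\theta$. Hence
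$y(S_\theta)\le\sum_i\min(y_i,0)+n\theta_0+\norm{x+y}_1$.
\end{proof}

\subsection{Smoothing the dual function}

Let $\xi$ have independent logistic coordinates, with density
$p(t)=e^{-t}/(1+e^{-t})^2$. We use that $p\le1/4$, that $|p'|\le p$, and that
$\E\norm\xi_\infty\le\ell$, which follows from $\Pr[|\xi_i|>t]\le2e^{-t}$. Define
\[
F(z)=\E\,\phi(z+\xi),\qquad D_i(z)=\partial_{ii}F(z).
\]
The function $F$ is smooth and convex.

\begin{lemma}\label{lem:smooth}
For all $z,z'\in\R^n$:
\begin{enumerate}
\item[(a)] $\phi(z)\le F(z)\le\phi(z)+3\ell$ and $\nabla F(z)=\E\,g(z+\xi)\in\B$.
\item[(b)] $\nabla^2F(z)$ is a nonnegative combination of the matrices
$(e_i-e_j)(e_i-e_j)^\top$. In particular $\nabla^2F(z)\preceq2\diag D(z)$.
\item[(c)] $D_i(z)\le1$ and $D_i(z')\le e^{2\norm{z-z'}_\infty}D_i(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from Jensen's inequality and the fact that $\phi$ is
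$3$-Lipschitz in $\ell_\infty$. By \eqref{eq:greedy} and submodularity, $g_i$ is
nonincreasing in $z_j$ for $j\ne i$, so $\partial_{ij}F\le0$. Since
$\sum_i\partial_iF=f(V)$ is constant, the rows of the Hessian sum to zero. This
is (b).

For (c), fix $(\xi_j)_{j\ne i}$ and let
$m_z(\theta)=f(i\mid\{j\ne i:z_j+\xi_j>\theta\})$. This step function increases
from $\alpha_-=f(i\mid V\setminus\{i\})$ to $\alpha_+=f(\{i\})$. For
$\lambda\in(\alpha_-,\alpha_+)$ put
$\theta_\lambda(z)=\inf\{\theta:m_z(\theta)>\lambda\}$, which does not depend on
$z_i$. Then
\[
\E_{\xi_i}\,g_i(z+\xi)=\alpha_-+\int_{\alpha_-}^{\alpha_+}
\Pr\nolimits_{\xi_i}[z_i+\xi_i\ge\theta_\lambda(z)]\,d\lambda,
\quad\text{so}\quad
D_i(z)=\E\int_{\alpha_-}^{\alpha_+}p(\theta_\lambda(z)-z_i)\,d\lambda .
\]
As $\alpha_+-\alpha_-\le3$, we get $D_i\le1$. If $\norm{z-z'}_\infty=\delta$,
submodularity gives $m_z(\theta-\delta)\le m_{z'}(\theta)\le m_z(\theta+\delta)$,
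and so $|\theta_\lambda(z')-\theta_\lambda(z)|\le\delta$. The argument of $p$
moves by at most $2\delta$, and $\log p$ is $1$-Lipschitz.
\end{proof}

\section{Nearly dimension-free algorithm}\label{sec:md}

By Lemma~\ref{lem:round}(a) it suffices to find $x\in[-1,1]^n$ and $y\in\B$ with
a small duality gap $\phi(x)+\norm y_1$. As in~\cite{MPVW}, we run Mirror Descent
on $x$, and $y$ is the average of the vertices that we meet.

To make the noise adjustable, let $\sigma$ be uniform in $\{-1,1\}^n$ and set
\[
\Psi(z,s)=\E\,F(z+s\circ\sigma).
\]
This function is jointly convex in $(z,s)$, and
$\phi(z)\le\Psi(z,s)\le\phi(z)+3\ell+3\norm s_\infty$. Its gradient in $s$
controls its curvature.

\begin{lemma}\label{lem:psi}
Let $s,s'\in[0.49,0.5]^n$ and $\norm{z'-z}_\infty\le0.01$. Put
$(y,h)=\nabla\Psi(z,s)$. Then $h\ge D(z)/6$, $\norm h_1\le3$, and
\[
\Psi(z',s')\le\Psi(z,s)+\ip y{z'-z}+\ip h{s'-s}+3\ip{D(z)}{(z'-z)^2+(s'-s)^2}.
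\]
\end{lemma}

\begin{proof}
We have $h_i=\E[\sigma_i\,\partial_iF(z+s\circ\sigma)]$, so $\norm h_1\le3$. Given
the other signs, the expectation over $\sigma_i$ is half the integral of $D_i$
along a segment of length $2s_i$. The segment lies within $\ell_\infty$ distance
$1/2$ of $z$, so $h_i\ge s_ie^{-1}D_i(z)\ge D_i(z)/6$ by
Lemma~\ref{lem:smooth}(c).

The segment from $z+s\circ\sigma$ to $z'+s'\circ\sigma$ lies within distance
$0.51$ of $z$. On it $\nabla^2F\preceq2e^{1.02}\diag D(z)\preceq6\diag D(z)$.
Apply Taylor's theorem and average over $\sigma$.
\end{proof}

\paragraph{The algorithm.}
Let $\eta=1/400$ and $x_0=0$. For $t=1,\dots,T$, set
\[
z_t=\eta\Big(x_{t-1}+\sum_{j<t}x_j\Big),\qquad s_t=\tfrac12-\eta x_{t-1}^2 .
\]
In one round, compute $g^k=g(z_t+s_t\circ\sigma^k+\xi^k)$ for $N$ independent
samples $(\sigma^k,\xi^k)$. Let $\hat y_t$ be the average of the $g^k$, and let
$\hat h_t$ be the positive part of the average of the $\sigma^k\circ g^k$. With
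$Y_t=\hat y_1+\dots+\hat y_t$, take the mirror step
\begin{equation}\label{eq:step}
x_t=\arg\min_{x\in[-1,1]^n}\ \ip{Y_t}{x}+\sum_i\Big(\hat h_{t,i}+\frac1n\Big)x_i^2 .
\end{equation}
The outputs are $\bar x=\frac1T\sum_{t=1}^Tx_t$ and $\bar y=Y_T/T\in\B$.

\begin{proposition}\label{prop:gap}
$\E[\phi(\bar x)+\norm{\bar y}_1]\le1600\,\ell/T+23\,n/N$.
\end{proposition}

\begin{proof}
For the analysis, choose $x_{T+1}\in\{-1,1\}^n$ with
$\ip{Y_T}{x_{T+1}}=-\norm{Y_T}_1$. Write $\Delta_t=x_t-x_{t-1}$ and
$(y_t,h_t)=\nabla\Psi(z_t,s_t)$. We bound from both sides the quantity
\[
\Gamma=\sum_{t=1}^T\Big(\ip{y_t}{x_t}-\ip{h_t}{x_{t+1}^2-x_t^2}
+\ip{h_t}{\Delta_{t+1}^2}\Big)
=\sum_{t=1}^T\Big(\ip{y_t}{x_t}-2\ip{h_t\circ x_t}{\Delta_{t+1}}\Big).
\]

\emph{Lower bound.} For $0\le t\le T$ let
$u_t=(\eta\sum_{j\le t}x_j,\ \frac12-\eta x_{t+1}^2)$. Then
\[
u_t-u_{t-1}=\eta\,(x_t,\ x_t^2-x_{t+1}^2),\qquad
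u_t-(z_t,s_t)=\eta\,(\Delta_t,\ x_{t-1}^2-x_{t+1}^2),
\]
and $(x_{t-1}^2-x_{t+1}^2)^2\le8\Delta_t^2+8\Delta_{t+1}^2$. Bound $\Psi(u_t)$
from above by Lemma~\ref{lem:psi}, and $\Psi(u_{t-1})$ from below by the tangent
plane at $(z_t,s_t)$. This gives
\[
\Psi(u_t)-\Psi(u_{t-1})\le\eta\ip{y_t}{x_t}-\eta\ip{h_t}{x_{t+1}^2-x_t^2}
+3\eta^2\ip{D(z_t)}{9\Delta_t^2+8\Delta_{t+1}^2}.
\]
Since $\norm{z_{t+1}-z_t}_\infty\le3\eta$, we have
$D(z_{t+1})\le\frac{10}9D(z_t)$. Using $D(z_t)\le6h_t$, the last terms sum to at
most
\[
162\eta^2\norm{h_1}_1+324\eta^2\sum_{t=1}^T\ip{h_t}{\Delta_{t+1}^2}
\le2\eta+\eta\sum_{t=1}^T\ip{h_t}{\Delta_{t+1}^2}.
\]
Therefore $\Psi(u_T)-\Psi(u_0)\le\eta(\Gamma+2)$. As
$\Psi(u_T)\ge\eta T\phi(\bar x)$ and $\Psi(u_0)\le3\ell+3/2$,
\begin{equation}\label{eq:gl}
T\phi(\bar x)\le\Gamma+1200\,\ell+602 .
\end{equation}

\emph{Upper bound.} Put $a_t=y_t-\hat y_t$ and $b_t=\hat h_t-h_t$. Summation by
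parts and the optimality condition for \eqref{eq:step} give
\[
\sum_t\ip{\hat y_t}{x_t}=-\norm{Y_T}_1-\sum_t\ip{Y_t}{\Delta_{t+1}}
\le-\norm{Y_T}_1+2\sum_t\ip{(\hat h_t+\tfrac1n)\circ x_t}{\Delta_{t+1}} .
\]
Hence
\[
\Gamma+\norm{Y_T}_1\le\sum_t\Big(\ip{a_t}{x_{t-1}}+\ip{a_t}{\Delta_t}
+2\ip{b_t\circ x_t}{\Delta_{t+1}}
+\tfrac1n\big(|x_{t+1}|^2-|x_t|^2-|\Delta_{t+1}|^2\big)\Big).
\]
The second term is at most $\frac n2|a_t|^2+\frac1{2n}|\Delta_t|^2$, and the third
is at most $2n|b_t|^2+\frac1{2n}|\Delta_{t+1}|^2$. After telescoping,
\begin{equation}\label{eq:gu}
\Gamma+\norm{Y_T}_1\le\tfrac32+\sum_t\Big(\ip{a_t}{x_{t-1}}+\tfrac n2|a_t|^2
+2n|b_t|^2\Big).
\end{equation}
Given the earlier rounds, $a_t$ has mean zero. Each sample has norm at most $3$,
so $\E|a_t|^2\le9/N$. Likewise $\E|b_t|^2\le9/N$, because $h_t\ge0$ and taking the
positive part can only reduce the error. Combine \eqref{eq:gl} with \eqref{eq:gu}
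and take expectations.
\end{proof}

\begin{theorem}\label{thm:md}
An $\eps$-minimizer can be found with probability at least $2/3$ using
$O(\log n/\eps)$ rounds and $O(n^2\log n/\eps^2)$ queries.
\end{theorem}

\begin{proof}
Take $T=\lceil4800\,\ell/\eps\rceil$ and $N=\lceil69n/\eps\rceil$, and return the
best level set of $\bar x$. By Lemma~\ref{lem:round}(a) its expected error is at
most $\eps/3$. Apply Markov's inequality.
\end{proof}

Here and below, running $k$ copies in parallel and keeping the best set lowers
the failure probability to $3^{-k}$.

\section{Improved bound when $\eps$ is small}\label{sec:path}

We now minimize the $\ell_2$ norm over $\B$, whose dual is
$\phi(x)+\frac12|x|^2$. After a slight smoothing, this function has the following
properties, and they are all we use.

\begin{definition}
A twice continuously differentiable $U:\R^n\to\R$ is \emph{$\kappa$-tame} if
\begin{enumerate}
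\item[(i)] $I\preceq\nabla^2U(x)\preceq\kappa I$ for all $x$;
\item[(ii)] there are at most $n^2$ fixed vectors $b_e$ such that every
$\nabla^2U(x)$ is a nonnegative combination of the matrices $b_eb_e^\top$;
\item[(iii)] we have an oracle which, given $x$, uses fresh randomness to return a
vector $\hat g$ with $\E\hat g=\nabla U(x)$ and $|\hat g-x|\le\kappa$.
\end{enumerate}
\end{definition}

Fix such a $U$ and an accuracy $\delta\in(0,1)$, and put
$L=\lceil\log(100n\kappa/\delta)\rceil$. Throughout, $\chi\sim N(0,I)$.

A \emph{state} is a triple $(x,A,\beta)$, where $A$ is an invertible matrix and
$\beta>0$. It stands for the query distribution $x+A\chi$, and we keep it close to
the minimizer of $\beta\,\E U(x+A\chi)-\log|\det A|$. Around a state we use local
coordinates $w=(v,X)$, with $v\in\R^n$ and $X$ symmetric, and the norm
$|w|^2=|v|^2+\norm X_F^2$. In these coordinates the objective is, up to a
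constant,
\[
G(w)=\beta\,\E\,U(x+A\zeta_w)-\log\det(I+X),\qquad
\zeta_w=\sqrt L\,v+(I+X)\chi .
\]
The \emph{residual} of the state is $|\nabla G(0)|$. Gaussian integration by parts
gives $\E[\nabla U(x+A\chi)\chi^\top]=HA$ with $H=\E\nabla^2U(x+A\chi)$, so
\begin{equation}\label{eq:res}
\nabla G(0)=\Big(\sqrt L\,\beta A^\top\E\nabla U(x+A\chi),\ \
\beta A^\top HA-I\Big).
\end{equation}

\begin{lemma}\label{lem:state}
If the residual is at most $1/2$, then $\norm A^2\le2/\beta$ and
$|\nabla U(x)|\le3\kappa\sqrt{n/\beta}$.
\end{lemma}

\begin{proof}
We have $\frac12I\preceq\beta A^\top HA\preceq\frac32I$ and
$I\preceq H\preceq\kappa I$. So $\norm A^2\le2/\beta$ and
$\norm{A^{-1}}^2\le2\kappa\beta$. The first component of \eqref{eq:res} then gives
$|\E\nabla U(x+A\chi)|\le\sqrt{\kappa/\beta}$. This expectation differs from
$\nabla U(x)$ by at most $\kappa\,\E|A\chi|\le\kappa\sqrt{2n/\beta}$.
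\end{proof}

\subsection{The local problem is well conditioned}

We work in the ball $\mathcal K=\{w:|w|\le1/(50L)\}$. Let $\omega_w$ be the density
of the law of $\zeta_w$ with respect to $N(0,I)$.

\begin{lemma}\label{lem:ratio}
For $w\in\mathcal K$, the random variable $\omega=\omega_w(\chi)$ satisfies
\[
\E\,\omega^4\le2,\qquad\Pr[\omega<1/2]\le e^{-L},\qquad
\E[\omega\,\mathbf 1_{\omega>2}]\le e^{-L}.
\]
\end{lemma}

\begin{proof}
The $k$-th moment of the density of $N(u,1+a)$ with respect to $N(0,1)$ is
\[
(1+a)^{-(k-1)/2}\,\big(1-(k-1)a\big)^{-1/2}
\exp\Big(\frac{k(k-1)u^2}{2(1-(k-1)a)}\Big).
\]
Suppose $|k|\ge2$ and $|ka|\le1/4$. The terms of the logarithm that are linear in
$a$ cancel, and $|\log(1+t)-t|\le t^2$ for $|t|\le1/2$, so the logarithm is at most
$2k^2(a^2+u^2)$. In an eigenbasis of $X$ the law of $\zeta_w$ is a product, and an
eigenvalue $\lambda$ gives $|a|\le3|\lambda|$. Hence, for $2\le|k|\le4L$,
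\[
\log\E\,\omega^k\le18k^2\big(L|v|^2+\norm X_F^2\big)\le k^2/(100L).
\]
Take $k=4$ for the first claim. For the others, take $k=\mp4L$ and use Markov's
inequality.
\end{proof}

The next lemma is the only place where property (ii) is used.

\begin{lemma}\label{lem:cond}
If the residual is at most $1/2$, then $\mu I\preceq\nabla^2G(w)\preceq\Lambda I$
for all $w\in\mathcal K$, where $\mu=1/700$ and $\Lambda=70L$.
\end{lemma}

\begin{proof}
Let $W(\zeta)=\beta A^\top\nabla^2U(x+A\zeta)A$. By assumption
$\frac12I\preceq\E W(\chi)\preceq\frac32I$. By (i), every $\zeta$ satisfies
$W(\zeta)\preceq\kappa\beta A^\top A\preceq\frac32\kappa I$. Put
$\bar W=\E W(\zeta_w)=\E[\omega_w(\chi)W(\chi)]$. Lemma~\ref{lem:ratio} gives
\[
\tfrac15I\preceq\tfrac12\big(\tfrac12-\tfrac32\kappa e^{-L}\big)I\preceq\bar W
\preceq\big(3+\tfrac32\kappa e^{-L}\big)I\preceq4I .
\]
The second derivative of $G$ at $w$ in a direction $(u,Z)$ is $Q_1+Q_2$, where
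\[
Q_1=\E\big[(\sqrt Lu+Z\chi)^\top W(\zeta_w)(\sqrt Lu+Z\chi)\big],\qquad
Q_2=\norm{(I+X)^{-1/2}Z(I+X)^{-1/2}}_F^2 .
\]
Clearly $\frac12\norm Z_F^2\le Q_2\le2\norm Z_F^2$.

We must bound $Q_3=\E[(Z\chi)^\top W(\zeta_w)Z\chi]$, in which the matrix and the
vector are dependent. Put $c_e=A^\top b_e$. Outside an event of probability at most
$2n^2e^{-4L}$, we have $\ip{c_e}{Z\chi}^2\le8L|Zc_e|^2$ for every $e$. Since
$W(\zeta_w)$ is a nonnegative combination of the $c_ec_e^\top$, this implies
\[
(Z\chi)^\top W(\zeta_w)Z\chi\le8L\tr(ZW(\zeta_w)Z).
\]
On the exceptional event we use $W\preceq\frac32\kappa I$, Cauchy--Schwarz, and
$\E|Z\chi|^4\le3\norm Z_F^4$. Altogether,
\[
Q_3\le8L\tr(Z\bar WZ)+\tfrac32\sqrt6\,\kappa ne^{-2L}\norm Z_F^2
\le33L\norm Z_F^2 .
\]

Now $Q_1\le2Lu^\top\bar Wu+2Q_3\le8L|u|^2+66L\norm Z_F^2$, which gives the upper
bound. In the other direction, $L|u|^2/5\le Lu^\top\bar Wu\le2Q_1+2Q_3$. Thus
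\[
|u|^2+\norm Z_F^2\le10Q_1+331\norm Z_F^2\le700(Q_1+Q_2).\qedhere
\]
\end{proof}

\subsection{Following the path}

Let $\rho=\mu/(200L)$. In this subsection, \emph{polynomial} means bounded by a
fixed polynomial in $n\kappa/\delta$.

\begin{lemma}[Recentering]\label{lem:center}
Let $(x,A,\beta)$ have residual at most $\rho$, with $\beta$ and $1/\beta$
polynomial, and let $\pi\in(0,1)$. One round of
$\mathrm{poly}(n\kappa/\delta)/\pi$ oracle calls yields, with probability at least
$1-\pi$, a state $(x',A',\beta)$ with residual at most $\rho/8$.
\end{lemma}

\begin{proof}
Let $w^*$ minimize $G$ on $\mathcal K$. By Lemma~\ref{lem:cond},
$|w^*|\le\rho/\mu$. So $w^*$ is an interior point and $\nabla G(w^*)=0$. Run
projected gradient descent on $\mathcal K$ from $w_0=0$, with step $1/\Lambda$ and
with gradients accurate to within $\nu=\mu\rho/(32\Lambda)$. Then
\[
|w_{j+1}-w^*|\le(1-\mu/\Lambda)|w_j-w^*|+\nu/\Lambda .
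\]
After $O(L\log L)$ steps we reach $w=(v,X)$ with $|w-w^*|\le\rho/(16\Lambda)$, and
hence $|\nabla G(w)|\le\rho/16$.

\emph{The new state.} Set $x'=x+\sqrt LAv$ and $A'=A(I+X)$. Let
$H'=\E\nabla^2U(x'+A'\chi)$ and $R=\beta A^\top H'A-(I+X)^{-2}$. The vector
\eqref{eq:res} of the new state is
\[
\big((I+X)\nabla_vG(w),\ \ (I+X)R(I+X)\big).
\]
Integration by parts gives $\nabla_XG(w)=\sym(R(I+X))$, whose Frobenius norm is at
least $(1-\norm X)\norm R_F$. As $\norm X\le1/50$, the new residual is at most
$2|\nabla G(w)|\le\rho/8$.

\emph{One round suffices.} Draw $\zeta\sim N(0,I)$ and call the oracle at
$x+A\zeta$, obtaining $\hat g$. For any fixed $w\in\mathcal K$, put
$\chi_w=(I+X)^{-1}(\zeta-\sqrt Lv)$. By a change of measure,
\[
\omega_w(\zeta)\Big(\sqrt L\,\beta A^\top\hat g,\
\sym(\beta A^\top\hat g\,\chi_w^\top)\Big)-\big(0,(I+X)^{-1}\big)
\]
has mean $\nabla G(w)$. Its second moment is polynomial by Cauchy--Schwarz. Indeed
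$\E\omega_w^4\le2$, $|\chi_w|\le2|\zeta|+2$ and
$|\hat g|\le\kappa+|x|+\norm A|\zeta|$, while $\norm A$ and
$|x|\le\kappa+|\nabla U(x)|$ are polynomial by Lemma~\ref{lem:state}.

The query point does not depend on $w$. We can therefore make all calls in one
round, and split them into independent batches, one for each gradient step. Since
$w_j$ depends only on earlier batches, Chebyshev's inequality and a union bound
finish the proof.
\end{proof}

\begin{theorem}\label{thm:tame}
If $U$ is $\kappa$-tame, then a point with $|\nabla U(x)|\le\delta$ can be found
with probability at least $1-\delta$, using $\mathrm{poly}(n\kappa/\delta)$ oracle
calls in $O(\sqrt n\log^2(n\kappa/\delta))$ rounds.
\end{theorem}

\begin{proof}
Start from $x=0$ and $A=\beta^{-1/2}I$, with $\beta=\rho^2/(\kappa^2(L+n))$. Put
$\psi=\nabla U(A\chi)-A\chi$, so that $|\psi|\le\kappa$ by (iii). The vector
\eqref{eq:res} equals $\sqrt\beta\,(\sqrt L\,\E\psi,\ \E[\psi\chi^\top])$, and its
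norm is at most $\rho$.

Now repeatedly apply Lemma~\ref{lem:center} and multiply $\beta$ by $1+\gamma$,
where $\gamma=\rho/(2\sqrt n)$. The change in $\beta$ multiplies the vector
\eqref{eq:res} by $1+\gamma$ and adds $\gamma(0,I)$. So the residual is at most
$\rho/4+\gamma\sqrt n\le\rho$ again. Stop when $\beta\ge9\kappa^2n/\delta^2$. Then
$|\nabla U(x)|\le\delta$ by Lemma~\ref{lem:state}. Both $\beta$ and $1/\beta$ stay
polynomial, and there are $O(L/\gamma)=O(\sqrt nL^2)$ steps. Take $\pi$ to be
$\delta$ divided by the number of steps.
\end{proof}

\begin{corollary}\label{cor:sqrt}
An $\eps$-minimizer can be found with probability at least $2/3$ using
$O(\sqrt n\log^2(n/\eps))$ rounds and $\mathrm{poly}(n/\eps)$ queries.
\end{corollary}

\begin{proof}
Let $\theta_0=\eps/(3n)$, $\tau=\eps\theta_0/(9\ell)$ and
$U(x)=\tau F(x/\tau)+\frac12|x|^2$. By Lemma~\ref{lem:smooth}, $U$ is
$(3+2/\tau)$-tame, with the vectors $e_i$ and $e_i-e_j$ ($i<j$) and the oracle
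$\hat g=x+g(x+\tau\xi)$. Apply Theorem~\ref{thm:tame} with
$\delta=\eps/(3\sqrt n)$. The point $y=\nabla F(x/\tau)\in\B$ satisfies
$\norm{x+y}_1=\norm{\nabla U(x)}_1\le\eps/3$. By convexity of $F$,
\[
\phi(x)-\ip yx\le\tau\big(F(x/\tau)-\ip y{x/\tau}\big)\le\tau F(0)\le3\tau\ell .
\]
By Lemma~\ref{lem:round}(b), the best level set of $x$ is an $\eps$-minimizer.
\end{proof}

\section{Lower bound}

We now show that the factor $1/\eps$ in Theorem~\ref{thm:md} is necessary.

\begin{theorem}\label{thm:lower}
Let $K\ge2$ and $r,Q\ge1$ be integers. Put $q=1-1/K$ and
$m=\lceil8K^2\log(8r(Q+1))\rceil$. Suppose $n\ge2m(r+1)$ and $\eps<q^r/(4K)$. Then
every randomized algorithm with at most $Q$ queries and fewer than $r$ rounds
fails, on some instance, to return an $\eps$-minimizer with probability at least
$3/4$.
\end{theorem}

\paragraph{Construction.}
Take disjoint layers $V_0,\dots,V_r$, each consisting of $m$ pairs of elements. Any
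other elements are ignored by the function. Form a hidden set $P$ by picking one
element of each pair, uniformly and independently. The imbalance of $S$ in layer
$k$ is
\[
d_k(S)=|S\cap V_k\cap P|-|(S\cap V_k)\setminus P|\in[-m,m].
\]
For $1\le k\le r$ put $E_k=V_{k-1}\cup V_k$, and define
\begin{align*}
c_k(S)&=\min\big\{|S\cap E_k|,\ \ |E_k\setminus S|,\ \
2m+m/K-|d_{k-1}(S)+d_k(S)|\big\},\\
f(S)&=\frac1{3mK}\Big(\sum_{k=1}^rq^{k-1}c_k(S)-d_0(S)\Big).
\end{align*}
Say that $S$ is \emph{balanced} on layer $k$ if $|d_k(S)|\le m/(2K)$.

\begin{lemma}\label{lem:inst}
The function $f$ is submodular, with $f(\emptyset)=0$ and $|f|\le1$. If $S$ is
balanced on layer $r$, then $f(S)\ge f(P)+q^r/(4K)$.
\end{lemma}

\begin{proof}
Join an auxiliary vertex to $E_k\cap P$, and another to $E_k\setminus P$, by edges
of weight $1$. Join the two auxiliary vertices by an edge of weight $m/K$. Then
$c_k(S)$ is the minimum, over the four placements of the auxiliary vertices, of the
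weight of the cut. Partial minimization preserves submodularity, and $d_0$ is
modular, so $f$ is submodular. The bound $|f|\le1$ follows from $0\le c_k\le2m$.

Next we claim that $c_k\ge d_{k-1}-qd_k$. The first two terms of the minimum are at
least $|d_{k-1}|+|d_k|$. Since $|a+b|+|a-b|\le2m$ for $a,b\in[-m,m]$, the third is
at least $m/K+|d_{k-1}-d_k|$, and $m\ge d_k$. This proves the claim.

Summing the claim gives $3mKf(S)\ge-q^rd_r(S)$, which is at least $-q^rm/4$ if $S$
is balanced on layer $r$. On the other hand $c_k(P)=m/K$ and $d_0(P)=m$, so
$3mKf(P)=-q^rm$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
By averaging, it suffices to treat a deterministic algorithm and a random $P$.
Obtain $f^{(t)}$ from $f$ by dropping the third term of $c_k$ for all $k>t$. This
function depends on $P$ only through the layers $0,\dots,t$. If $S$ is balanced on
the layers $t,\dots,r$, every dropped term is at least $2m$, so $f^{(t)}(S)=f(S)$.

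Run the algorithm, answering round $t$ according to $f^{(t)}$, and regard its output
as a query of round $r$. The queries of round $t$ are independent of the choices in
the layers $t,\dots,r$. By Hoeffding's inequality, such a query is unbalanced on a
given one of these layers with probability at most
$2e^{-m/(8K^2)}\le1/(4r(Q+1))$. So with probability at least $3/4$ this never
happens. The run then coincides with the run on $f$, and its output is balanced on
layer $r$. By Lemma~\ref{lem:inst} the output is not an $\eps$-minimizer.
\end{proof}

Taking $K=r$, for which $q^r\ge1/4$, we obtain:

\begin{corollary}\label{cor:lower}
For $\eps$ below an absolute constant, finding an $\eps$-minimizer with
$\mathrm{poly}(n)$ queries requires $\Omega(\min\{1/\eps,(n/\log n)^{1/3}\})$ rounds.
\end{corollary}

Taking $K=2$ instead recovers the $\Omega(n/\log n)$ bound of~\cite{CGJS22} for
exponentially small $\eps$. Some dependence on $\eps$ in the next theorem is
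therefore unavoidable.

\section{Applications}

\subsection{Weakly polynomial minimization}

For points deep inside a polytope, \cite{MPVW} obtain a logarithmic dependence on
$1/\eps$ by solving to fixed accuracy and magnifying what is left. We do the same,
with what is left described by a \emph{lattice}, that is, a family of sets closed
under union and intersection. A lattice is stored through its least member, its
greatest member, and the implications ``$i\in S\Rightarrow j\in S$'' that its
members obey. The reduction in the next lemma is standard~\cite{Schrijver}.

\begin{lemma}\label{lem:lattice}
Suppose that the values of $f$ on a given nonempty lattice $\cL$ lie in an interval
of length $R$. Then $f$ can be minimized over $\cL$ to within $R/(2n^4)$, with
probability at least $2/3$, in $O(\sqrt n\log^2n)$ rounds and $\mathrm{poly}(n)$
queries.
\end{lemma}

\begin{proof}
For a subset $S$ of the greatest member of $\cL$, let $\cl S$ be the least member
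containing $S$, and put $\tilde f(S)=f(\cl S)+R(|\cl S|-|S|)$. The function
$T\mapsto f(T)+R|T|$ is nondecreasing and submodular on $\cL$. Moreover
$\cl(S\cup S')=\cl S\cup\cl S'$ and $\cl(S\cap S')\subseteq\cl S\cap\cl S'$. Hence
$\tilde f$ is submodular. Its values lie in an interval of length $(n+1)R$, and
$\tilde f(S)\ge f(\cl S)$ with equality on $\cL$. Shift and scale $\tilde f$, apply
Corollary~\ref{cor:sqrt} with $\eps=\Theta(n^{-5})$, and return the closure of the
output.
\end{proof}

\begin{theorem}\label{thm:weak}
An $\eps$-minimizer can be found with probability at least $2/3$ using
$O(\sqrt n\log n\log(n/\eps))$ rounds and $\mathrm{poly}(n,\log(1/\eps))$ queries.
In particular, a submodular function with integer values in $[-M,M]$ can be
minimized exactly in $O(\sqrt n\log n\log(nM))$ rounds with
$\mathrm{poly}(n,\log M)$ queries.
\end{theorem}

\begin{proof}
We stop the algorithm at the stated budget and compare its answer with $\emptyset$
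and $V$. So we may assume that there is a minimizer $S^*\notin\{\emptyset,V\}$. Let
$e(S)=f(S)-f(S^*)$. We maintain a lattice $\cL\ni S^*$ and a number $R$ such that
$e\le R$ on $\cL$. Initially $\cL=2^V$ and $R=2$.

A phase works as follows. Let $\Delta=R/(2n^4)$. For all $i\ne j$ in parallel, if
the lattice $\{S\in\cL:i\in S,\ j\notin S\}$ is nonempty, find a member $S_{ij}$
that minimizes $f$ on it to within $\Delta$. Keep those $S_{ij}$ whose value is
within $\Delta$ of the best value found. Replace $\cL$ by the lattice that they
generate, and $R$ by $R/n$.

If $i\in S^*$ and $j\notin S^*$, then $e(S_{ij})\le\Delta$, so $S_{ij}$ is kept.
Thus the new lattice contains
\[
S^*=\bigcup_{i\in S^*}\ \bigcap_{j\notin S^*}S_{ij},
\]
and every kept set has $e\le2\Delta$. Since $e$ is nonnegative and submodular, both
$e(S\cup S')$ and $e(S\cap S')$ are at most $e(S)+e(S')$. Each member of the new
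lattice is a union of at most $n$ intersections of at most $n^2$ kept sets. So it
has $e\le2n^3\Delta=R/n$, as required.

After $\lceil\log(2/\eps)/\log n\rceil$ phases, every member of $\cL$ is an
$\eps$-minimizer. Each phase takes $O(\sqrt n\log^2n)$ rounds by
Lemma~\ref{lem:lattice}. We repeat each call in parallel often enough for a union
bound over all calls.
\end{proof}

\subsection{Matroid intersection}

Let two matroids on $V$ be given by rank oracles $r_1,r_2$, and let $h_j(z)$ be the
largest weight $z(I)$ of an independent set of the $j$-th matroid. We use the weight
splitting theorem~\cite{Edmonds,Frank}: for $c\ge0$, the largest weight
$\mathrm{OPT}(c)$ of a common independent set equals
\[
\min_z\Phi(z),\qquad\text{where }\Phi(z)=h_1(z)+h_2(c-z),
\]
and the minimum is attained at some $0\le z\le c$.

\begin{theorem}
A largest common independent set can be found with probability at least $2/3$ using
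$\mathrm{poly}(n)$ rank queries in $O(\sqrt n\log^2n)$ rounds.
\end{theorem}

\begin{proof}
We first compute $\mathrm{OPT}(c)$ for positive integer weights of polynomial size.
Add an element $0$. Put $f_j(S)=r_j(S)/n$ if $0\notin S$, and $f_j(S)=0$ otherwise.
This function is submodular, because $r_j$ is submodular and nondecreasing, and its
Lov\'asz extension at $(z,0)$ is $h_j(z)/n$. Let $F_j$ be its smoothing, and set
\[
\Phi_\tau(z)=n\tau F_1(z/\tau,0)+n\tau F_2((c-z)/\tau,0),\qquad
U(z)=4|c|^2\,\Phi_\tau(z)+\tfrac12|z|^2 .
\]
By Lemma~\ref{lem:smooth}, an inverse-polynomial $\tau$ gives
$\Phi\le\Phi_\tau\le\Phi+1/8$. A principal submatrix of a Laplacian is a Laplacian
plus a nonnegative diagonal matrix, so $U$ is $\mathrm{poly}(n)$-tame. An oracle
call consists of two greedy computations. Theorem~\ref{thm:tame} with
$\delta=1/(12(n+1))$ finds $z$ with $U(z)\le\min U+1/2$. Comparing with an optimal
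splitting gives $\Phi(z)\le\mathrm{OPT}(c)+3/8$, so
$\mathrm{OPT}(c)=\lfloor\Phi(z)\rfloor$.

Now draw the $c_i$ independently and uniformly from $\{4n^2+1,\dots,4n^2+4n\}$. A
heaviest common independent set then has maximum cardinality. By the Isolation
Lemma~\cite{MVV}, it is unique with probability at least $1-n/(4n)=3/4$. In that
case it consists of the elements $i$ with $\mathrm{OPT}(c+e_i)>\mathrm{OPT}(c)$.
Compute these $n+1$ values in parallel.
\end{proof}

\end{document}
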